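\documentclass[11pt,reqno,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\bZ}{\mathbb Z}
\newcommand{\bC}{\mathbb C}
\newcommand{\cW}{\mathcal W}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\bk}{\mathbf k}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ev}{\mathrm{ev}}
\DeclareMathOperator{\Symp}{Symp}
\DeclareMathOperator{\Map}{Map}

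\begin{document}

\title[Symplectomorphisms of products of two-spheres]{Symplectomorphisms of Products of Two-Spheres via Framed Bordism}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Using framed bordism classes of moduli spaces of pseudoholomorphic spheres, we prove that every symplectomorphism of the monotone product $(S^2)^n$ is stably homotopic to a permutation of the factors. For $n\le 9$ it is homotopic to one. Analogous statements hold for families. As a consequence, the space of symplectic forms on $(S^2)^n$ in the monotone class is disconnected for every $n\geq 3$, even within one deformation class. Its components are told apart by torsion in the homotopy groups of $S^3$. In particular, $S^2\times S^2\times S^2$ carries eight cohomologous, deformation equivalent and pairwise non-isotopic symplectic forms.
\end{abstract}

\maketitle
\tableofcontents

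\section{Introduction}

\subsection{Background}
Let $X=(S^2)^n$ carry the product form $\omega=\sigma_1+\dots+\sigma_n$, where each factor has area $1$. For $n=2$, Gromov proved in \cite{Gr85} that $\Symp(X,\omega)$ retracts onto the group generated by $\SO(3)^2$ and the exchange of the factors. His proof produces foliations by holomorphic spheres from positivity of intersections, which is only available in dimension four. For $n\geq 3$ the homotopy type of $\Symp(X,\omega)$ is unknown. To our knowledge, it was not even known which homotopy classes of self-maps of $(S^2)^3$ contain a symplectomorphism.

This is closely related to the uniqueness problem for symplectic forms, surveyed in \cite{Sa13}. Two symplectic forms are \emph{deformation equivalent} if a path of symplectic forms joins them, and \emph{isotopic} if the path can be chosen in a fixed cohomology class. McDuff \cite{McD87} found cohomologous forms on $S^2\times S^2\times T^2$ that are deformation equivalent but not isotopic. She distinguished them by the Hopf invariant of a loop of holomorphic spheres. Seidel \cite{Sei99} used parametrised Gromov--Witten invariants to find classes in the odd homotopy groups of $\mathrm{Diff}(\bC P^l\times\bC P^m)$ that do not come from symplectomorphisms. Recently, Smith and Ward \cite{SW26} recast McDuff's invariant as the bordism class of the moduli space inside the space of all maps from $S^2$ to the target. They obtained simply connected monotone examples, starting in dimension eight with the product of $S^2$ and a cubic threefold.

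The examples of \cite{McD87,SW26} depend on rational cohomology in odd degree. A product of two-spheres has none, and its homologically trivial self-maps form a finite group up to homotopy. One therefore has to detect torsion in the homotopy groups of spheres. In \cite[\S2.2]{SW26}, Smith and Ward observe that oriented bordism misses double suspensions, and they leave open how to attach invariants to more general stable or unstable classes.

\subsection{Framed moduli spaces}
The tangent bundle of $X$ is a sum of complex line bundles, each of which is stably trivial as a real bundle. We will see that this makes the moduli spaces of parametrised spheres in the class of a factor stably parallelisable, for every regular family of compatible almost complex structures. Projecting such a sphere to another factor gives a map $S^2\to S^2$ of degree zero, and hence a point of $\Omega^2S^3$. Thus we obtain classes in the reduced framed bordism groups $\pi^s_*(\Omega^2S^3)$. They detect the following homomorphism.

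\begin{definition}
For $q\geq 2$, let
\[
h\colon \pi_q(S^3)\cong\pi_{q-2}(\Omega^2S^3)\longrightarrow\pi^s_{q-2}(\Omega^2S^3)
\]
be the stabilisation map. We write $c_k$ for the order of $h(\pi_{2k}(S^3))$.
\end{definition}

Every stably nontrivial class survives under $h$, and so do some stably trivial ones. In Appendix \ref{app} we read off from Toda's calculations that $h$ is injective for $q\le 7$ and for even $q\le 18$. In particular,
\[
(c_2,\dots,c_9)=(2,\,12,\,2,\,15,\,4,\,336,\,6,\,30).
\]
For $q=3$ our invariant is a version of McDuff's Hopf invariant. The use of framed moduli spaces goes back to the Floer homotopy programme of Cohen, Jones and Segal \cite{CJS95}; Abouzaid \cite{Ab12} applied it to Lagrangian embeddings.

\subsection{Main results}
Two maps $Y\to X$ are \emph{stably homotopic} if the induced maps of spectra $\Sigma^\infty Y_+\to\Sigma^\infty X_+$ are homotopic.

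\begin{theorem}\label{thm:maps}
Every symplectomorphism of $((S^2)^n,\omega)$ is stably homotopic to a permutation of the factors. If $n\le 9$, it is homotopic to a permutation of the factors.
\end{theorem}

For families, the role of the permutations is taken by the rotations.

\begin{theorem}\label{thm:families}
Let $r\geq1$ and $\Phi\in\pi_r(\Symp(X,\omega))$. There is a class $R\in\pi_r(\SO(3)^n)$ such that the map $S^r\times X\to X$ defined by $R\Phi$ is stably homotopic to the projection.

If $h$ is injective on $\pi_{r+2k}(S^3)$ for $1\le k\le n$, then $\pi_r(\Symp(X,\omega))$ and $\pi_r(\SO(3)^n)$ have the same image in $\pi_r(\Map(X,X),\id)$. This is the case if $r+2n\le 7$, or if $r$ is even and $r+2n\le18$.
\end{theorem}

Many of the homotopy classes excluded by Theorem \ref{thm:maps} contain diffeomorphisms. Pulling back $\omega$ gives the following.

\begin{theorem}\label{thm:forms}
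For $n\geq3$, the symplectic forms on $(S^2)^n$ that are cohomologous and deformation equivalent to $\omega$ fall into at least
\[
\prod_{k=2}^{n-1}c_k^{\,n\binom{n-1}{k}}
\]
isotopy classes. In particular, the space of symplectic forms in the class $[\omega]$ is disconnected.
\end{theorem}

The bound is $8$ for $n=3$ and $96^4$ for $n=4$. The simplest example is the pullback of $\omega$ under
\[
(x_1,x_2,x_3)\longmapsto\bigl(g(x_2,x_3)\cdot x_1,\,x_2,\,x_3\bigr),
\]
where $S^3$ acts by rotations and $g\colon S^2\times S^2\to S^4\to S^3$ is a map of degree one followed by the suspended Hopf map. It is a monotone toric K\"ahler form with the same Gromov--Witten invariants as $\omega$, but it is not isotopic to $\omega$.

In dimension six, surgery theory turns Theorem \ref{thm:maps} into a statement about smooth isotopy.

\begin{corollary}\label{cor:smooth}
Every symplectomorphism of $(S^2\times S^2\times S^2,\omega)$ is smoothly isotopic to the composite of a permutation of the factors and a diffeomorphism supported in a ball.
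\end{corollary}

We do not know whether the second statement of Theorem \ref{thm:maps} holds for $n\geq10$. Our method also does not decide whether the isotopy in Corollary \ref{cor:smooth} can be taken to end at the permutation itself.

\section{Self-maps of a product of spheres}\label{sec:top}

We regard $S^3$ as the unit quaternions and $S^2$ as the unit imaginary quaternions, with the action $q\cdot x=qxq^{-1}$. We also identify $S^2$ with $\bC\cup\{\infty\}$ so that the base point $\bk$ corresponds to $0$. Let $e\in H^2(S^2;\bZ)$ be the positive generator, $e_l$ its pullback from the $l$-th factor of $X$, and $A_l$ the homology class of that factor.

\subsection{Coordinates}
The following description of maps to $S^2$ is classical; compare \cite{KMT12}.

\begin{lemma}\label{lem:lift}
Let $(Y,Y')$ be a finite CW pair such that $Y'$ is a retract of $Y$. Suppose $p,p'\colon Y\to S^2$ agree on $Y'$ and $p^*e=p'^*e$. Then $p'=g\cdot p$ for some $g\colon Y\to S^3$ with $g|_{Y'}=1$. If $H^1(Y,Y';\bZ)=0$, then $g$ is unique up to homotopy relative to $Y'$. Any homotopy of $p'$ relative to $Y'$ is covered by such a homotopy of $g$.
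\end{lemma}

\begin{proof}
The space $\{(x,x',q):q\cdot x=x'\}$ is a principal circle bundle over $S^2\times S^2$, with action $q\mapsto qe^{\theta x}$. It has the section $q=1$ over the diagonal, so its Euler class is a multiple of $e_1-e_2$. The maps $g$ are the sections of its pullback under $(p,p')$ that extend the section $1$ over $Y'$. The obstruction to their existence lies in $H^2(Y,Y')$. This group injects into $H^2(Y)$, where the Euler class vanishes. Two sections differ by a map $Y/Y'\to S^1$, which gives uniqueness. The last claim is the homotopy lifting property.
\end{proof}

Give $X$ the product cell structure. Its closed cells are
\[
X_I=\{x: x_l=0\text{ for }l\notin I\},\qquad I\subset\{1,\dots,n\}.
\]
Fix $r\geq0$ and a base point $s_0\in S^r$. We filter $Z=S^r\times X$ by
\[
Z_{-1}=\{s_0\}\times X,\qquad Z_k=Z_{-1}\cup\bigl(S^r\times X^{(2k)}\bigr).
\]

\begin{definition}
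An \emph{$r$-family} is a map $\Phi=(\Phi_1,\dots,\Phi_n)\colon Z\to X$ with $\Phi(s_0,\cdot)=\id$ and $\Phi^*e_l=e_l$ for all $l$. It is \emph{symplectic} if it is smooth and every $\Phi(s,\cdot)$ is a symplectomorphism. Homotopies of families are taken relative to $Z_{-1}$, and families are composed for each $s$ separately.
\end{definition}

A $0$-family is just a self-map of $X$ acting trivially on cohomology. For $r\geq1$ the condition $\Phi^*e_l=e_l$ is automatic. This is clear for $r\neq2$, and for $r=2$ it follows from $e_l^2=0$.

By Lemma \ref{lem:lift} we can write
\begin{equation}\label{eq:coord}
\Phi_i(s,x)=g_i(s,x)\cdot x_i,\qquad g_i\colon Z\to S^3,\quad g_i|_{Z_{-1}}=1 .
\end{equation}
Any map that is homotopic relative to $Z_{-1}$ to such a $g_i$ is called an \emph{$i$-th coordinate} of $\Phi$. Homotopic families have the same coordinates. If the constant map $1$ is an $i$-th coordinate for every $i$, then $\Phi$ is homotopic to the projection.

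\begin{example}\label{ex:rot}
Let $r=1$. The loop of rotations of $S^2$ by the angle $\theta\in[0,2\pi]$ about $\bk$ has the coordinate
\[
\kappa(\theta,x)=e^{\theta\bk/2}e^{-\theta x/2}.
\]
It equals $1$ for $x=\bk$. Comparing real parts shows that $\kappa^{-1}(-1)$ is the single point $(\pi,-\bk)$. There $\partial_\theta\kappa=-\bk$, while the derivatives in $x$ span the imaginary quaternions orthogonal to $\bk$. Hence $\kappa\colon S^1\times S^2\to S^3$ has degree $\pm1$.
\end{example}

\subsection{Leading terms}
The quotient $Z_k/Z_{k-1}$ is a wedge of spheres of dimension $r+2k$, one for each $I$ with $|I|=k$. If $g\colon Z\to S^3$ equals $1$ on $Z_{k-1}$, its restrictions to these spheres are classes
\[
\alpha_I(g)\in\pi_{r+2k}(S^3),\qquad |I|=k.
\]
If they all vanish, then $g$ is homotopic relative to $Z_{k-1}$ to a map that equals $1$ on $Z_k$.

\begin{definition}
An $i$-th coordinate $g$ is \emph{normalised} if $g=1$ on $Z_0$ and, in case $r=1$, also $\alpha_{\{i\}}(g)=0$. A family is \emph{normalised} if it has a normalised $i$-th coordinate for each $i$.
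\end{definition}

\begin{lemma}\label{lem:normal}
For every $r$-family $\Phi$ there is a smooth based map $R\colon S^r\to\SO(3)^n$ such that $R\Phi$ is normalised.
\end{lemma}

\begin{proof}
Compose the $i$-th factor with the rotation $g_i(s,0)^{-1}$. This replaces $g_i$ by $g_i(s,0)^{-1}g_i(s,x)$, which equals $1$ on $Z_0$. If $r=1$, then $\alpha_{\{i\}}$ is the degree of the coordinate on $S^1\times X_{\{i\}}$. By Example \ref{ex:rot}, composing with a loop of rotations of the $i$-th factor changes this degree by $\pm1$ and preserves the condition on $Z_0$. So the degree can be made zero. Finally, replace $R$ by a homotopic smooth map.
\end{proof}

\subsection{Framed bordism}
Framings are always stable. Let $\Omega$ be a path-connected based space. A closed framed $d$-manifold $N$ with a map $\rho\colon N\to\Omega$ defines a class in $\pi_d^s(\Omega_+)$. We write $[N,\rho]$ for its image in $\pi^s_d(\Omega)$. It is a framed bordism invariant, and it vanishes if $\rho$ is homotopic to a constant map, whatever the framing.

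\begin{lemma}\label{lem:hurewicz}
Let $(Y,Y')$ be a CW pair whose relative cells have dimension at least $d$, and let $\theta\colon Y\to\Omega$ send $Y'$ to the base point. Suppose $\nu\colon N\to Y$ maps $[N]$ to $\pm[c]\in H_d(Y,Y')$ for a relative $d$-cell $c$. Then $[N,\theta\nu]$ is, up to sign, the stable class of $\theta\colon c/\partial c\to\Omega$.
\end{lemma}

\begin{proof}
The class $[N,\theta\nu]$ comes from $\pi_d^s(Y/Y')$, and the Hurewicz map $\pi^s_d(Y/Y')\to H_d(Y,Y')$ is an isomorphism.
\end{proof}

The lemma only involves the orientation of $N$. We will therefore need to know that framings exist, but never which ones occur.

\section{The framed cobordism}\label{sec:moduli}

Let $\Phi$ be a symplectic $r$-family. Fix a set $I$ with $k\geq1$ elements and an index $j\in I$, and put $d=r+2k-2$. Write $X=S^2\times B$, where the first factor is the $j$-th one. Let $B_K\subset B$ be the closed cell indexed by $K=I\setminus\{j\}$, and set $G=\mathrm{PSL}(2,\bC)$. The aim of this section is to prove the following.

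\begin{proposition}\label{prop:cobordism}
There are a compact framed $(d+1)$-manifold $W$ with boundary $N_0\sqcup N_1$ and a map $u=(u_1,\dots,u_n)\colon W\times S^2\to X$ with the following properties.
\begin{enumerate}[\normalfont(a)]
\item Each $u(w,\cdot)$ represents $A_j$.
\item For $w\in N_0$, the map $u(w,\cdot)$ has the form $z\mapsto(\gamma z,b)$ with $\gamma\in G$ and $b\in B$.
\item There is a map $\nu=(s,\gamma,b)\colon N_1\to S^r\times G\times B$ such that $u(w,z)=\Phi(s,\gamma z,b)$ on $N_1\times S^2$.
\item The map $(s,b)$ sends $[N_1]$ to $\pm[S^r\times B_K]\in H_d(S^r\times B,\{s_0\}\times B)$.
\end{enumerate}
\end{proposition}

Let $J_0$ be the product complex structure. The $J_0$-holomorphic spheres in the class $A_j$ are the maps $z\mapsto(\gamma z,b)$. They are regular, because they pull $TX$ back to $\mathcal O(2)\oplus\mathcal O^{n-1}$. Hence $\Phi(s,\cdot)_*J_0$ is an $\omega$-compatible almost complex structure that is regular for $A_j$, and its spheres in this class are the maps $z\mapsto\Phi(s,\gamma z,b)$.

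\begin{construction}
Since the space of compatible almost complex structures is contractible, we can choose a smooth family $J_{s,t}$, for $(s,t)\in S^r\times[0,1]$, with $J_{s,0}=J_0$ and $J_{s,1}=\Phi(s,\cdot)_*J_0$. Set
\[
\cW=\{(s,t,v): v\colon S^2\to X\text{ is $J_{s,t}$-holomorphic and represents }A_j\}.
\]
We do not divide by reparametrisations. As $A_j$ is primitive, all these spheres are simple. By \cite[Proposition 3.2.1]{MS12} and the Sard--Smale theorem, $\cW$ is cut out transversely for a generic family with the given boundary values. It is then an oriented manifold of dimension $r+2n+5$. Its boundary is $\cW_0\sqcup\cW_1$, where $\cW_t\cong S^r\times G\times B$ lies over $t\in\{0,1\}$.

Consider the evaluation map
\[
\ev\colon\cW\to(S^2)^3\times(S^2)^{n-k},\qquad (s,t,v)\mapsto\bigl(v_j(0),v_j(1),v_j(\infty),(v_l(0))_{l\notin I}\bigr).
\]
Choose a common regular value $y=(p_0,p_1,p_\infty,(q_l))$ of $\ev$ and $\ev|_{\partial\cW}$ such that $p_0,p_1,p_\infty$ are distinct. Define
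\[
W=\ev^{-1}(y),\qquad N_t=W\cap\cW_t,\qquad u((s,t,v),z)=v(z).
\]
Then $W$ has dimension $d+1$, and we orient it as a preimage. Properties (a)--(c) hold by construction.
\end{construction}

\begin{lemma}
$W$ is compact.
\end{lemma}

\begin{proof}
Every nonconstant holomorphic sphere has positive integer area, and $\omega(A_j)=1$. Hence an unmarked stable map of genus zero in the class $A_j$ has only one component. Given a sequence $(s_m,t_m,v_m)$ in $W$, Gromov compactness \cite[Theorem 5.3.1]{MS12} provides a subsequence and $\gamma_m\in G$ such that $(s_m,t_m)$ converges and $v_m\gamma_m$ converges smoothly to a sphere $v$. We may assume that $\gamma_m^{-1}(0)$, $\gamma_m^{-1}(1)$ and $\gamma_m^{-1}(\infty)$ converge. The $j$-th component of $v$ maps their limits to $p_0,p_1,p_\infty$, so the limits are distinct. Therefore $\gamma_m$ converges in $G$, and $v_m$ converges as well.
\end{proof}

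\begin{lemma}\label{lem:framing}
$W$ has a framing that induces its orientation.
\end{lemma}

\begin{proof}
The normal bundle of $W$ in $\cW$ is trivial, and $S^r\times[0,1]$ is stably parallelisable. Hence $TW$ is stably isomorphic to the real index bundle of the linearised Cauchy--Riemann operators. These form a family of real-linear Cauchy--Riemann operators on the complex vector bundle
\[
E\to W\times S^2,\qquad E_{((s,t,v),z)}=(T_{v(z)}X,J_{s,t}).
\]
Such families form an affine space. Thus the index in $KO(W)$ depends only on the isomorphism class of $E$.

Deforming $J_{s,t}$ to $J_{s,0}$ shows that $E\cong\bigoplus_l u_l^*TS^2$. Let $L_l$ be the restriction of $u_l^*TS^2$ to $W\times\{0\}$. Complex line bundles are classified by $c_1$, and $H^2(W\times S^2)=H^2(W)\oplus H^0(W)$. Hence
\[
u_j^*TS^2\cong L_j\boxtimes\mathcal O(2),\qquad u_l^*TS^2\cong L_l\boxtimes\mathcal O\quad(l\neq j).
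\]
Computing with the product operators, we find that the index is $L_j^{\oplus3}\oplus\bigoplus_{l\neq j}L_l$. Each $L_l$ is a pullback of $TS^2$, so it is stably trivial as a real bundle. Thus $W$ has a framing. Reflecting it on some components if necessary, we obtain the given orientation.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:cobordism}]
It remains to check (d). Embed $G$ in $(S^2)^3$ as an open subset by $\gamma\mapsto(\gamma0,\gamma1,\gamma\infty)$. The restriction of $\ev$ to $\cW_1$ extends to the closed manifold $S^r\times(S^2)^3\times B$ by
\[
(s,z_0,z_1,z_\infty,b)\mapsto\bigl(\Phi_j(s,z_0,b),\Phi_j(s,z_1,b),\Phi_j(s,z_\infty,b),(\Phi_l(s,z_0,b))_{l\notin I}\bigr).
\]
The preimage of $y$ is still $N_1$, since $p_0,p_1,p_\infty$ are distinct. As $\Phi^*e_l=e_l$, this preimage is Poincar\'e dual to the product of the top class of $(S^2)^3$ with $\prod_{l\notin I}e_l$. It is thus homologous to $S^r\times\{\mathrm{pt}\}\times B_K$. The boundary orientation of $\cW_1$ differs from the product orientation by one sign on each component. For $r\geq1$ there is only one component, and for $r=0$ only one contributes to the relative class. This proves (d).
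\end{proof}

\section{Homotopy classes of symplectomorphisms}

\subsection{The unstable obstruction}
We first compare each sphere of the cobordism with a constant map in a factor other than the $j$-th.

\begin{lemma}\label{lem:rho}
In the setting of Proposition \ref{prop:cobordism}, let $i\neq j$ and let $g$ be an $i$-th coordinate of $\Phi$. There is a map $\rho\colon W\times S^2\to S^3$ with $\rho(\cdot,0)=1$ whose restrictions to $N_0\times S^2$ and $N_1\times S^2$ are homotopic, relative to $z=0$, to the constant map $1$ and to
\begin{equation}\label{eq:theta}
g(s,\gamma z,b)\,g(s,\gamma0,b)^{-1}
\end{equation}
respectively.
\end{lemma}

\begin{proof}
The maps $u_i(w,z)$ and $u_i(w,0)$ agree on $W\times\{0\}$. Both have degree zero in $z$, so they pull $e$ back to the same class. Lemma \ref{lem:lift} gives $\rho$ with $u_i(w,z)=\rho(w,z)\cdot u_i(w,0)$. Its restriction to $N_t\times S^2$ is determined up to homotopy by this equation, because $H^1(N_t\times S^2,N_t\times\{0\})=0$. On $N_0$ the constant map solves the equation. On $N_1$ we have $u_i(w,z)=g_i(s,\gamma z,b)\cdot b_i$ by \eqref{eq:coord}, so \eqref{eq:theta} with $g=g_i$ is a solution. Replacing $g_i$ by $g$ changes \eqref{eq:theta} by a homotopy.
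\end{proof}

\begin{theorem}\label{thm:obstruction}
Let $\Phi$ be a symplectic $r$-family, and let $g$ be an $i$-th coordinate that equals $1$ on $Z_{k-1}$, where $k\geq1$. Then
\[
h(\alpha_I(g))=0
\]
for every $I$ with $|I|=k$, except possibly when $r=1$ and $I=\{i\}$.
\end{theorem}

\begin{proof}
Since $\pi_2(S^3)=0$, we may assume $d=r+2k-2\geq1$.

Suppose first that $I\neq\{i\}$. Choose $j\in I\setminus\{i\}$ and apply Proposition \ref{prop:cobordism}. Regard the map $\rho$ of Lemma \ref{lem:rho} as a map $W\to\Omega^2S^3$, and \eqref{eq:theta} as a map
\[
\theta\colon Y=S^r\times G\times B\to\Omega^2S^3 .
\]
Since $\rho|_{N_0}$ is null-homotopic, bordism invariance gives $[N_1,\theta\nu]=0$.

Let $Y'\subset Y$ be the set where $s=s_0$ or $b\in B^{(2k-4)}$. As $S^2\times B^{(2k-4)}\subset X^{(2k-2)}$, the map $\theta$ sends $Y'$ to the base point. The relative cells of $(Y,Y')$ have dimension at least $d$. Since $G$ is connected, the projection forgetting $\gamma$ induces an isomorphism on relative homology in degree $d$. By Proposition \ref{prop:cobordism}(d), $\nu_*[N_1]$ is therefore the class of the cell $S^r\times\{1\}\times B_K$, up to sign. On this cell $g(s,0,b)=1$, so $\theta$ restricts to the adjoint of $\pm\alpha_I(g)$. Lemma \ref{lem:hurewicz} now yields $h(\alpha_I(g))=\pm[N_1,\theta\nu]=0$.

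Suppose next that $I=\{i\}$ and $r\geq2$. Let $M$ be the space of self-maps of $S^2$ of degree one, and let $F\subset M$ consist of those fixing $0$. The group $\SO(3)$ acts freely on $M$ by postcomposition. We identify the homotopy type of
\[
\Omega=\SO(3)\backslash M=\SO(2)\backslash F
\]
as in \cite{Ha90}. The map $\Omega^2S^3\to F$ sending $\rho$ to $z\mapsto\rho(z)\cdot z$ is a fibration with contractible fibre $\Omega^2S^1$. By Example \ref{ex:rot}, the $\SO(2)$-orbit of the identity generates $\pi_1(F)\cong\bZ$. Hence the universal cover $\widetilde F$ maps to $\Omega$ by a weak equivalence.

Apply Proposition \ref{prop:cobordism} with $j=i$, and map $W$ to $\Omega$ by $w\mapsto[u_i(w,\cdot)]$. On $N_0$ this map takes values in the contractible subspace $\SO(3)\backslash G$. On $N_1$ it is homotopic to $\theta\nu$, where now
\[
\theta(s,\gamma,b)=[\,z\mapsto g(s,\gamma z,b)\cdot\gamma z\,].
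\]
Thus $[N_1,\theta\nu]=0$. The map $\theta$ sends $Y'=\{s_0\}\times G\times B$ into $\SO(3)\backslash G$, so after a homotopy it is constant there. By Lemma \ref{lem:hurewicz}, the sphere $s\mapsto\theta(s,1,0)$ vanishes in $\pi_r^s(\Omega)$. This sphere is the image of the adjoint of $\pm\alpha_{\{i\}}(g)$ in $\pi_r(F)$, which lifts to $\widetilde F$ because $r\geq2$. The lift vanishes in $\pi_r^s(\widetilde F)\cong\pi^s_r(\Omega)$. Hence the adjoint vanishes in $\pi^s_r(F)\cong\pi_r^s(\Omega^2S^3)$.
\end{proof}

\begin{corollary}\label{cor:unstable}
If $h$ is injective on $\pi_{r+2k}(S^3)$ for $1\le k\le n$, then every normalised symplectic $r$-family is homotopic to the projection.
\end{corollary}

\begin{proof}
Start with a normalised $i$-th coordinate. By Theorem \ref{thm:obstruction} and induction on $k$, it can be homotoped to equal $1$ on $Z_k$ for $k=1,\dots,n$. Since $Z_n=Z$, the constant map is an $i$-th coordinate.
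\end{proof}

\subsection{The stable obstruction}
For large $n$ the induction above may stop at a class in the kernel of $h$. In stable cohomotopy $\pi_s^*$ it always goes through. A closed framed $m$-manifold $P$ has an integration map $\int_P\colon\pi_s^q(P)\to\pi^s_{m-q}$, which is linear over $\pi^s_*$ and invariant under framed bordism. For $q=m$ it is evaluation on the ordinary fundamental class, and $\pi_s^q(P)=0$ for $q>m$.

\begin{theorem}\label{thm:stable}
Every normalised symplectic $r$-family is stably homotopic to the projection.
\end{theorem}

\begin{proof}
Let $g$ be a normalised $i$-th coordinate. We claim that its class $[g]\in\pi_s^3(Z,Z_{-1})$ vanishes. The collapse maps $Z\to S^r\wedge(S^2)^{\wedge I}$ define classes $\varepsilon_I\in\pi_s^{r+2|I|}(Z,Z_{-1})$. Their images in ordinary cohomology are dual to the classes $[S^r\times X_I]$, so they form a basis over $\pi_*^s$. Write
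\[
[g]=\sum_I\beta_I\,\varepsilon_I,\qquad\beta_I\in\pi^s_{r+2|I|-3}.
\]
Restricting to $S^r\times X_{\{i\}}$ shows that $\beta_\emptyset=0$ and that $\beta_{\{i\}}$ is the stable class of $\pm\alpha_{\{i\}}(g)$. The latter vanishes by normalisation if $r=1$. Otherwise it vanishes by Theorem \ref{thm:obstruction}, since stabilisation factors through $h$.

Suppose $[g]\neq0$, and choose $I$ of minimal size $k$ with $\beta_I\neq0$. Then there is an index $j\in I\setminus\{i\}$. Apply Proposition \ref{prop:cobordism} and Lemma \ref{lem:rho}, and let $P=N_1\times S^2$. This is a framed manifold of dimension $m=r+2k$. The bordism $W\times S^2$ shows that $\int_P[\rho]=0$.

On $P$, the map $\rho$ is homotopic to $(g\psi)(g\psi')^{-1}$, where
\[
\psi(w,z)=(s,\gamma z,b),\qquad\psi'(w,z)=(s,\gamma0,b).
\]
The map $S^3\times S^3\to S^3$, $(a,a')\mapsto aa'^{-1}$, pulls the generator $\iota\in\pi_s^3(S^3)$ back to $\iota_1-\iota_2+\vartheta\,\iota_1\iota_2$ for some $\vartheta\in\pi_3^s$. Hence
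\[
[\rho]=\psi^*[g]-\psi'^*[g]+\vartheta\cdot\psi^*[g]\cdot\psi'^*[g]\qquad\text{in }\pi_s^3(P).
\]
The last term is a combination of classes of degree at least $2m>m$, so it vanishes. In the first two terms, only the $\varepsilon_{I'}$ with $|I'|=k$ survive, and their integrals are computed in ordinary homology. We have $\psi'_*[P]=0$, since $\psi'$ factors through $N_1$. After the orientation-preserving change of variable $z\mapsto\gamma z$ on $P$, the map $\psi$ becomes the product of $(s,b)$ with the identity of $S^2$. Thus $\psi_*[P]=\pm[S^r\times X_I]$ in $H_m(Z,Z_{-1})$ by Proposition \ref{prop:cobordism}(d). We conclude that $0=\int_P[\rho]=\pm\beta_I$, a contradiction. This proves the claim.

Since $\Sigma^\infty S^3_+\simeq S^3\vee S^0$, each normalised coordinate $g_i$ is stably homotopic to the constant map $1$. Up to homotopy, $\Phi_+$ is the composite
\[
Z_+\xrightarrow{\ \Delta\ }(Z_+)^{\wedge(n+1)}\xrightarrow{\ g_1\wedge\dots\wedge g_n\wedge\mathrm{pr}\ }(S^3_+)^{\wedge n}\wedge X_+\longrightarrow X_+,
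\]
where the last map is the action. Replacing each $g_i$ by $1$ does not change the stable class, and it turns $\Phi$ into the projection.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:maps} and \ref{thm:families}}
Let $\phi$ be a symplectomorphism. The classes of square zero in $H^2(X;\bZ)$ are the multiples of the $e_l$, so $\phi^*$ permutes the $e_l$ up to sign. It preserves $[\omega]=\sum e_l$, so all signs are positive. After composing with a permutation, $\phi$ is therefore a symplectic $0$-family. For $r\geq1$, every class in $\pi_r(\Symp(X,\omega))$ is represented by a symplectic $r$-family.

In both cases Lemma \ref{lem:normal} normalises the family by composing it with rotations. For $r=0$ this does not change the homotopy class. The stable statements now follow from Theorem \ref{thm:stable}. The unstable ones follow from Corollary \ref{cor:unstable} and Proposition \ref{prop:toda}. \qed

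\begin{proof}[Proof of Corollary \ref{cor:smooth}]
By Theorem \ref{thm:maps} we may assume that $\phi$ is homotopic to the identity. A homotopy defines an element of the smooth structure set of $X\times[0,1]$ relative to the boundary. Its normal invariant lies in $[\Sigma X_+,G/O]$, where $G/O$ is the usual classifying space of surgery theory. This set is trivial, because the cells of $\Sigma X_+$ other than the base point have dimensions $1,3,5,7$ and $G/O$ has no homotopy in these degrees. By the surgery exact sequence \cite[Chapter 10]{Wa99}, our element lies in the $L_8(\bZ)$-orbit of the identity. That group acts by connected sum with homotopy $7$-spheres. Hence $\phi$ is pseudo-isotopic to a diffeomorphism supported in a ball. As $X$ is simply connected of dimension six, the two are isotopic by Cerf's theorem \cite{Ce70}.
\end{proof}

\section{Non-isotopic symplectic forms}

Throughout this section $r=0$. Coordinates are then maps $X\to S^3$, and by Lemma \ref{lem:lift} they are unique up to homotopy.

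\subsection{Twists}
The diffeomorphisms we use are of the same type as those in \cite{McD87,Sei99,SW26}.

\begin{definition}
Let $i\notin I$ and $\alpha\in\pi_{2|I|}(S^3)$. Choose a smooth map $g\colon X\to S^3$ that depends only on the variables in $I$ and is homotopic to the collapse $X\to(S^2)^{\wedge I}$ followed by $\alpha$. The \emph{twist} $f_{i,I,\alpha}$ is the diffeomorphism that replaces $x_i$ by $g(x)\cdot x_i$ and fixes the other variables.
\end{definition}

A twist acts trivially on cohomology. Its $i$-th coordinate is $g$, and its other coordinates are constant.

\begin{lemma}\label{lem:deform}
If $f$ is a twist, then $f^*\omega$ is deformation equivalent to $\omega$.
\end{lemma}

\begin{proof}
Put $\omega'=\sum_{l\neq i}\sigma_l$ and $\tau_t=(1-t)\sigma_i+tf^*\sigma_i$. Each $\tau_t$ is closed and restricts to the standard area form on the fibres of the projection forgetting $x_i$. Hence
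\[
(\omega'+\epsilon\tau_t)^n=n\epsilon\,\omega'^{\,n-1}\wedge\sigma_i+O(\epsilon^2),
\]
and for small $\epsilon>0$ the forms $\omega'+\epsilon\tau_t$ are symplectic for all $t\in[0,1]$. They join $\omega'+\epsilon\sigma_i$ to $f^*(\omega'+\epsilon\sigma_i)$. Increasing $\epsilon$ to $1$ at both ends proves the claim.
\end{proof}

\begin{remark}
The forms $\omega'+\epsilon\tau_t$ are cohomologous. By Moser's theorem, every twist is therefore isotopic to a symplectomorphism once the rotated sphere is small enough. Thus Theorem \ref{thm:maps} fails for general product forms.
\end{remark}

\subsection{Proof of Theorem \ref{thm:forms}}
Let $\cE$ be the set of homotopy classes of self-maps of $X$ that act trivially on cohomology. By Whitehead's theorem it is a group under composition. Taking coordinates identifies it with the set $[X,S^3]^n$, which is finite because all groups $\pi_{2k}(S^3)$ are finite. Let $\cE^k\subset\cE$ consist of the classes whose coordinates are null-homotopic on $X^{(2k-2)}$. Then $\cE^2=\cE$ and $\cE^{n+1}=\{\id\}$.

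\begin{lemma}\label{lem:graded}
For $k\geq2$ the set $\cE^k$ is a subgroup, and the leading terms of the coordinates define a homomorphism
\[
a_k\colon\cE^k\to\bigoplus_{i=1}^n\ \bigoplus_{|I|=k}\pi_{2k}(S^3)
\]
with kernel $\cE^{k+1}$.
\end{lemma}

\begin{proof}
The suspension $\Sigma X$ splits as a wedge of spheres, compatibly with skeleta. Hence $[\Sigma X^{(2k)},S^3]\to[\Sigma X^{(2k-2)},S^3]$ is onto. The Puppe sequence, which is an exact sequence of groups, then shows that $\bigoplus_{|I|=k}\pi_{2k}(S^3)\to[X^{(2k)},S^3]$ is injective. So the classes $\alpha_I(g)$ depend only on the homotopy class of $g$, and they all vanish exactly when $g$ is null-homotopic on $X^{(2k)}$.

If $f$ and $f'$ have $i$-th coordinates $g$ and $g'$, then $ff'$ has the $i$-th coordinate $(g\circ f')\,g'$. We may take $f'$ to be cellular. It then induces a self-map of $X/X^{(2k-2)}$ that is the identity on $H_{2k}=\pi_{2k}$. Hence $g\circ f'$ equals $1$ on $X^{(2k-2)}$ if $g$ does, and it has the same leading terms as $g$. Leading terms add under pointwise multiplication. Thus $\cE^k$ is closed under composition and $a_k$ is additive. As $\cE$ is finite, $\cE^k$ is a subgroup.
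\end{proof}

The diffeomorphisms $f$ that act trivially on cohomology and for which $f^*\omega$ is deformation equivalent to $\omega$ form a group. Let $\cD\subset\cE$ be its image, and let $\cH\subset\cD$ be the subgroup of classes that contain a symplectomorphism. Suppose $f^*\omega$ and $f'^*\omega$ are isotopic. By Moser's theorem there is a diffeomorphism $\chi$, isotopic to the identity, such that $f'\chi f^{-1}$ preserves $\omega$. Hence $\cH[f]=\cH[f']$. The number of isotopy classes is therefore at least
\[
[\cD:\cH]=\prod_{k=2}^n\,\bigl[a_k(\cD\cap\cE^k):a_k(\cH\cap\cE^k)\bigr],
\]
where the equality follows from Lemma \ref{lem:graded}.

Apply $h$ to each summand of the target of $a_k$. By Theorem \ref{thm:obstruction}, this kills $a_k(\cH\cap\cE^k)$. So the $k$-th factor of the product is at least the order of $ha_k(\cD\cap\cE^k)$. By Lemma \ref{lem:deform}, every twist $f_{i,I,\alpha}$ with $|I|=k$ lies in $\cD\cap\cE^k$. Its image under $a_k$ is $\alpha$ in the summand $(i,I)$ and zero in all others. There are $n\binom{n-1}{k}$ pairs $(i,I)$ with $i\notin I$. Hence the $k$-th factor is at least $c_k^{\,n\binom{n-1}{k}}$. Since $c_2=2$, the product exceeds $1$ for $n\geq3$. \qed

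\appendix
\section{The homomorphism $h$ in low degrees}\label{app}

Let $E^\infty$ denote stabilisation, and let $H\colon\pi_q(S^3)\to\pi_q(S^5)$ be the Hopf invariant, induced by the James map $\Omega S^3\to\Omega S^5$. Composing $h$ with the evaluation maps
\[
\Sigma^2\Omega^2S^3\to S^3\qquad\text{and}\qquad\Sigma^2\Omega^2S^3\to\Sigma^2\Omega^2S^5\to S^5
\]
gives $E^\infty$ and $E^\infty H$ respectively. Hence both vanish on the kernel of $h$.

\begin{proposition}\label{prop:toda}
The homomorphism $h$ is injective on $\pi_q(S^3)$ for $q\le7$ and for even $q\le18$.
\end{proposition}

\begin{proof}
For $q\le5$, the map $E^\infty$ is injective. For the other values we use the following groups and generators, taken from \cite[Chapters V--VII, X, XIII and XIV]{To62} in the notation used there.
\[
\begin{array}{c|l|l}
q&\text{$2$-primary part}&\text{odd part}\\ \hline
6&\bZ_4\,\nu'&\bZ_3\,\alpha_1\\
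7&\bZ_2\,\nu'\eta_6&0\\
8&\bZ_2\,\nu'\eta_6^2&0\\
10&0&\bZ_3\,\alpha_2\oplus\bZ_5\,\alpha_1\\
12&\bZ_2\,\mu_3\oplus\bZ_2\,\eta_3\varepsilon_4&0\\
14&\bZ_4\,\mu'\oplus\bZ_2\,\varepsilon_3\nu_{11}\oplus\bZ_2\,\nu'\varepsilon_6&\bZ_3\,\alpha_3\oplus\bZ_7\,\alpha_1\\
16&\bZ_2\,\nu'\eta_6\mu_7&\bZ_3\,\alpha_1\beta_1\\
18&\bZ_2\,\bar\varepsilon_3&\bZ_3\,\alpha_4\oplus\bZ_5\,\alpha_2
\end{array}
\]
Injectivity can be checked one prime at a time. Each generator of odd order is stably nontrivial. At the prime $2$, the same source gives
\[
E^\infty\nu'=2\nu,\quad H(\nu')=\eta_5,\quad H(\varepsilon_3)=\nu_5^2,\quad H(\mu')=\mu_5,\quad 2\mu'=\eta_3^2\mu_5 .
\]
Stably, $\nu$ has order $8$, the classes $\eta^2$, $\eta^3$, $\eta^2\mu$ and $\bar\varepsilon$ are nonzero, and $\nu^3,\mu,\eta\varepsilon$ form a basis of $\pi_9^s\cong\bZ_2^3$. Recall also that $H(\beta\circ\Sigma\gamma)=H(\beta)\circ\Sigma\gamma$.

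It follows that $E^\infty$ is injective on the $2$-primary part for $q=6,12,18$. For $q=7,8,16$, the map $E^\infty H$ sends the generator to $\eta^2$, $\eta^3$ and $\eta^2\mu$ respectively. For $q=14$, it sends the three generators to $\mu$, $\nu^3$ and $\eta\varepsilon$. Its kernel on the $2$-primary part is thus generated by $2\mu'$, and $E^\infty(2\mu')=\eta^2\mu\neq0$.
\end{proof}

\begin{remark}
The framing of Lemma \ref{lem:framing} is needed already for $n=3$. The adjoint of $2\nu'=\eta_3^3$ factors as $S^4\to S^2\to\Omega^2S^3$, and $\widetilde\Omega_4^{\SO}(S^2)=0$. As in \cite[\S2.2]{SW26}, this class is therefore invisible in the oriented bordism of $\Omega^2S^3$.
\end{remark}

\end{document}
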